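\documentclass[11pt]{article}
\usepackage[a4paper,margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\C}{\mathbf{C}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\G}{\mathbf{G}}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Or}{\mathrm{O}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Mp}{\mathrm{Mp}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\rk}{\operatorname{rank}}
\newcommand{\wt}[1]{\overline{#1}}
\newcommand{\mfr}[1]{\mathfrak{#1}}
\newcommand{\mca}[1]{\mathcal{#1}}

\title{\textsc{Isolated Unitary Representations of Complex Spin Groups Which Occur in No Lattice Quotient}}
\author{Claude}
\date{Autonomous unpublished manuscript}

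\begin{document}
\maketitle

\section*{Notations and Terminology}

$G$: the group $\Spin(N,\C)$ with $N=2n+1\ge 5$. We fix a maximal compact subgroup $K$.

$|\cdot|$: the normalized absolute value of a local field, so that $|z|=z\bar z$ on $\C$.

$\pi(\nu)$: for $\nu\in\C^n$, the spherical constituent of the principal series of $\SO(N,\C)$ induced from $\prod_i|t_i|^{\nu_i}$. We view it as a representation of $G$, and of $\Or(N,\C)$ with $-1$ acting trivially. When we refer to individual coordinates, we arrange that $\re\nu_1\ge\dots\ge\re\nu_n\ge0$. The trivial representation has parameter $\rho=(n-\frac12,\dots,\frac12)$. We use the same notation for $\Sp(2k,\C)$, whose trivial representation has parameter $(k,\dots,1)$.

$c(\tau)$: the multiset of unramified characters attached to a spherical representation $\tau$ over a local field. It has $d$ members for $\GL_d$. For an orthogonal group in $2r+1$ variables and for the metaplectic group $\Mp_{2r}$, it has $2r$ members and is stable under inversion.

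``exponent'': a character has \emph{exponent} $e\in\R$ if its modulus is $|\cdot|^e$.

``occurs'' and ``isolated'': an irreducible unitary representation \emph{occurs} in $L^2(\Gamma\backslash G)$ if it is isomorphic to a closed invariant subspace. It is \emph{isolated} if it is an open point of the unitary dual.

``lattice'': any discrete subgroup of finite covolume. No congruence condition is imposed.

\section*{Summary}

Let $\Pi_k$ be the spherical unipotent representation of $\Spin(N,\C)$ attached to the nilpotent orbit $(2^{2k},1^{N-4k})$, where $N$ is odd and $k\ge1$. We prove that $\Pi_k$ occurs in $L^2(\Gamma\backslash G)$ for some lattice $\Gamma$ if and only if $N-4k\le3$. For $k\ge2$ and $N-4k\ge5$ the representation $\Pi_k$ is isolated. Hence an isolated unitary representation of a linear simple Lie group need not be automorphic, even when all lattices are allowed. The case $k=1$ shows that the minimal representation of type $B_n$, $n\ge4$, occurs for no lattice. The proofs do not depend on Arthur's endoscopic classification.

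\section{Introduction}

Automorphic forms are one of the main sources of unitary representations. Induction and deformation account for the continuous families in a unitary dual, but they do not produce its isolated points. In many cases these points have been found inside a space $L^2(\Gamma\backslash G)$. Arthur's conjectures \cite{Ar89} give a framework for this, and Burger, Li and Sarnak \cite{BLS92} initiated the study of the part of the unitary dual that congruence subgroups can detect. We are concerned with the following question.

\begin{quote}
\emph{Does every isolated unitary representation of a linear simple Lie group occur in $L^2(\Gamma\backslash G)$ for some lattice $\Gamma$?}
\end{quote}

\subsection{Isolated representations and covering groups}

For split classical $p$-adic groups, Tadi\'c \cite{Ta23} conjectured that isolated representations are automorphic. Our results do not bear on the $p$-adic statement. The question above is its archimedean counterpart, with ``automorphic'' taken in the widest sense.

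Over $\C$ one has to go beyond congruence subgroups, as the oscillator representation of $\Sp(2n,\C)$ shows. Complex groups have unipotent representations attached to non-special orbits \cite{Ba89}, and these lie outside Arthur's framework. The known way to realize them uses covering groups. An adelic cover splits at a complex place, so its automorphic forms give functions on $\Gamma\backslash G$ with $\Gamma$ a noncongruence lattice. The minimal representation is realized in this way in type $C_n$ by Weil's theta series, and in types $G_2$, $B_3$ and $F_4$ by \cite{GRS97b}, \cite{BFG03} and \cite{Gi19}. In types $D$ and $E$ no cover is needed \cite{GRS97a}. Type $B_n$ with $n\ge4$ is missing from this list.

For non-uniform lattices there is a known obstruction. The nilpotent orbits which support maximal Fourier coefficients satisfy parity conditions, see \cite{Mo96}, \cite{JLS16} and \cite{GGS21}. Uniform lattices have no Fourier coefficients. For congruence subgroups of anisotropic special orthogonal groups, Bergeron, Millson and M\oe glin \cite{BMM17} used Arthur's classification to show that certain highly non-tempered representations are theta lifts. That method does not reach all lattices. A general lattice also detects representations of the spin group with non-trivial central character, and genuine representations of a cover of the spin group. Neither kind takes part in the theta correspondence.

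\subsection{Main results}

For $k\ge1$ and $N\ge4k+1$, put
$$\Pi_k:=\pi(\nu^0),\qquad \nu^0=\big(n-k-\tfrac12,\dots,\tfrac32,\tfrac12;\ k,\dots,2,1\big).$$
This is the theta lift of the trivial representation of $\Sp(2k,\C)$. It is unitary, and $\Pi_1$ is the minimal representation.

\begin{thm}\label{main}
Let $k\ge1$ and let $N\ge4k+1$ be odd.
\begin{enumerate}
\item[(i)] The representation $\Pi_k$ occurs in $L^2(\Gamma\backslash G)$ for some lattice $\Gamma\subset G$ if and only if $N-4k\le3$.
\item[(ii)] If $k\ge2$ and $N-4k\ge5$, then $\Pi_k$ is isolated.
\end{enumerate}
\end{thm}

So the answer to the question is negative. The first example given by the theorem is the representation $\pi(\frac72,\frac52,2,\frac32,1,\frac12)$ of $\Spin(13,\C)$. An isolated representation which is weakly contained in a unitary representation is a subrepresentation of it. These examples are therefore absent from the support of every $L^2(\Gamma\backslash G)$.

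The existence statement in (i) is due to Bump, Friedberg and Ginzburg \cite{BFG03}. Non-occurrence for non-uniform lattices is an application of the parity obstruction mentioned above. The main work concerns uniform lattices, for which we prove more. Write $\theta$ for the theta lift from $\Sp(2k,\C)$ to $\Or(N,\C)$.

\begin{thm}\label{main2}
Let $N-4k\ge5$, and let $\sigma$ be an irreducible spherical unitary representation of $\Sp(2k,\C)$. Suppose $\theta(\sigma)$ occurs in $L^2(\Gamma\backslash G)$ for a uniform lattice $\Gamma$, and let $F$ be the number field over which $\Gamma$ is defined. Then $\sigma$ is the component at the complex place of a genuine cuspidal automorphic representation of $\Mp_{2k}(\A_F)$.
\end{thm}

Here is the idea. By the congruence subgroup property, $\theta(\sigma)$ is a component of an automorphic representation $\pi$ of a Brylinski--Deligne cover of $\Spin(V)$, with $V$ anisotropic. The kernel of the map to $\SO(V)$ acts trivially on $\pi\otimes\bar\pi$. We can therefore study this tensor product on $\SO(V)$, by the principle of Burger and Sarnak \cite{BS91} applied at two places at once. At the complex place it has one exponent that is separated from the others. This forces a pole of an $L$-function, and so a theta lift from $\Mp_{4k}$. At a finite place we then obtain a bound on the nilpotent orbits of $\pi_v$, and the bound implies that the kernel acts trivially on $\pi$ itself. A second application of the $L$-function argument finishes the proof.

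\section{Lattices and Brylinski--Deligne covers}

Let $F$ be a number field with exactly one complex place $v_0$, and let $\A$ be its ring of adeles. Let $V$ be an $N$-dimensional quadratic space over $F$ which is definite at every real place. Put $\G=\Spin(V)$ and $G_v=\G(F_v)$. By the Hasse--Minkowski theorem, $V$ is anisotropic if and only if $F$ has a real place.

The invariant quadratic form with value $1$ on short coroots determines a central extension
$$1\longrightarrow\mu(F)\longrightarrow\wt\G(\A)\longrightarrow\G(\A)\longrightarrow1,$$
where $\mu(F)$ is the group of roots of unity in $F$ (cf. \cite{De96}, \cite{BD01}). It splits over $\G(F)$, and canonically over unipotent subgroups. It also splits over the archimedean factors, which are simply connected. We write $\wt G_v$ for the local covers; those at distinct places commute.

\begin{lm}\label{perfect}
Let $v$ be finite and let $V_0\subseteq V_v$ be a nondegenerate subspace of dimension at least $5$. The preimage $\wt H$ of $H=\Spin(V_0)$ in $\wt G_v$ is perfect, and it acts trivially on each of its finite-dimensional smooth representations.
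\end{lm}
\begin{proof}
Since $\dim V_0\ge5$, the group $H$ is absolutely simple and isotropic, and its short coroots are short coroots of $\G$. By functoriality, $\wt H$ is a push-out of Deligne's extension of $H$ by $\mu(F_v)$ along a surjection. That extension is universal \cite{Pr04}, so $\wt H$ is perfect. The kernel of a finite-dimensional smooth representation is open and normal, so it maps onto $H$. Thus $\wt H$ acts through an abelian quotient, which must be trivial.
\end{proof}

Let $Z_v$ be the kernel of $\wt G_v\to\SO(V_v)$, and let $Z_\A$ be the kernel of $\wt\G(\A)\to\SO(V)(\A)$. These subgroups are central, because the groups $G_v$ are perfect.

\begin{prop}\label{adelic}
Let $N\ge9$, and suppose a spherical representation $\Pi$ occurs in $L^2(\Gamma\backslash G)$ for a lattice $\Gamma$. Then there exist $F$ and $V$ as above and an irreducible subrepresentation
$$\pi=\otimes_v\pi_v\subset L^2\big(\G(F)\backslash\wt\G(\A)\big)$$
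with $\pi_{v_0}=\Pi$, on which $G_v$ acts trivially for real $v$. The lattice $\Gamma$ is uniform if and only if $V$ is anisotropic.
\end{prop}
\begin{proof}
By Margulis' arithmeticity theorem, $\Gamma$ is commensurable with an arithmetic subgroup of $\G(F)$, for some $F$ and $V$ and some isomorphism $G\simeq G_{v_0}$. The choice of isomorphism does not affect the class of $\pi(\nu)$. The last assertion is Godement's criterion.

Let $\widehat G$ be the completion of $\G(F)$ with respect to its arithmetic subgroups, and let $C$ be the kernel of $\widehat G\to\G(\A_f)$. Kneser \cite{Kne79} proved that $C$ is central when $\dim V\ge8$ and the archimedean rank is at least two. The group $\G(F)$ is perfect, so $C$ is dual to the metaplectic kernel, and $|C|\le|\mu(F)|$ by \cite{PR96}.

The closure of $\G(F)$ in $\wt\G(\A_f)$ maps onto $\G(\A_f)$ by strong approximation. It therefore contains all commutators, and so is the whole group by Lemma \ref{perfect}. We obtain a surjection $\widehat G\to\wt\G(\A_f)$ that maps $C$ onto $\mu(F)$. By the bound on $|C|$ it is an isomorphism.

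Hence $\Gamma$ contains $\G(F)\cap\wt K_f$ for some compact open $\wt K_f\subset\wt\G(\A_f)$. It follows that $\Pi$ occurs in the space of adelic $L^2$-functions invariant under the real factors. The $\Pi$-isotypic part of this space is unitary and admissible, so it has an irreducible summand.
\end{proof}

\section{Representations at the complex place}

From here to the end of Section \ref{uniform} we assume $N-4k\ge5$, that is, $n\ge2k+2$.

\subsection{Theta lifts in the stable range}

Let $\sigma$ be an irreducible unitary representation of $\Sp(2k,\C)$. Then $\theta(\sigma)$ is irreducible and unitary \cite{Li89a}. In the spherical case one has (cf. \cite{AB95})
\begin{equation}\label{sph lift}
\theta(\pi(\kappa))=\pi\big(n-k-\tfrac12,\dots,\tfrac12;\ \kappa\big).
\end{equation}

We identify $\mfr g=\mfr{so}(N,\C)$ with $\Lambda^2\C^N$. Let $Y_0\subset Y$ be isotropic subspaces of dimensions $2k$ and $n$. Let $P\subset\SO(N,\C)$ be the stabilizer of $Y_0$, and let $U$ be its unipotent radical. The center of $U$ is $\Lambda^2Y_0$, and its nondegenerate characters form one open $P$-orbit. The stabilizer of such a character $\beta$ is $SU$, where
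$$S=\Sp(2k,\C)\times\SO(N-4k,\C).$$
Let $\omega_\beta$ be the oscillator representation of $SU$. For an irreducible unitary representation $\tau$ of $S$, put $R(\tau)=\mathrm{Ind}_{SU}^P(\tau\otimes\omega_\beta)$. We use the following results of J.-S.~Li, which rest on Howe's theory of rank.

\begin{thm}[\cite{Li89a}, \cite{Li89b}]\label{Li}
\
\begin{enumerate}
\item[(1)] One has $\theta(\sigma)|_P\simeq R(\sigma^\vee\boxtimes\mathbf 1)$.
\item[(2)] The restriction of an irreducible unitary representation of $\Or(N,\C)$ to $\Lambda^2Y$ has its spectral measure concentrated on the alternating forms of a single rank. This rank is $2k$ if and only if the representation is $\theta(\sigma)$ or $\theta(\sigma)\otimes\det$ for some $\sigma$.
\end{enumerate}
\end{thm}

\begin{prop}\label{isolated}
If $k\ge2$, then $\Pi_k$ is isolated.
\end{prop}
\begin{proof}
By the topological form of Mackey's theory \cite{Gr78}, the map $\tau\mapsto R(\tau)$ is a homeomorphism from the unitary dual of $S$ onto an open subset of that of $P$. Both factors of $S$ have rank at least two, so $S$ has property (T). Thus $R(\mathbf 1)=\Pi_k|_P$ is an open point. It corresponds to an ideal $J$ of $C^*(P)$ isomorphic to the algebra of compact operators.

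Let $\pi_i\to\Pi_k$ in the unitary dual of $G$. For large $i$ the representation $\pi_i$ is spherical and $J$ acts non-trivially on it. Hence $R(\mathbf 1)$ is a subrepresentation of $\pi_i|_P$. Since $\Lambda^2Y\subset P$, the spectral measure of $\pi_i$ gives positive mass to the forms of rank $2k$. By Theorem \ref{Li}(2), $\pi_i=\theta(\sigma_i)$ on $\SO(N,\C)$ for some $\sigma_i$. By Theorem \ref{Li}(1), $\sigma_i$ is trivial. So $\pi_i=\Pi_k$.
\end{proof}

\subsection{Two elements of the annihilator}

We let $\mfr g$ act on smooth vectors by holomorphic derivatives. We consider two kinds of pairs $(\mfr u,p)$, where $\mfr u\subset\mfr g$ is an abelian subalgebra and $p\in\mathrm{Sym}(\mfr u)$ is homogeneous.
\begin{enumerate}
\item[(A)] $\mfr u=a\wedge a^\perp$ for an isotropic vector $a\neq0$, and $p=\sum_i(a\wedge y_i)^2$, where $\{y_i\}$ is an orthonormal basis of $a^\perp/a$.
\item[(B)] $\mfr u=\Lambda^2Y'$ for an isotropic subspace $Y'$ with basis $a_1,\dots,a_{2k+2}$, and $p$ is the Pfaffian of the matrix $(a_i\wedge a_j)$.
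\end{enumerate}

\begin{lm}\label{ann}
In both cases $p$ annihilates $\Pi_k$.
\end{lm}
\begin{proof}
Let $W=\C^{2k}$, with dual bases $\{w_\alpha\}$ and $\{w^\alpha\}$ for the symplectic form. The algebras $\mfr g$ and $\mfr{sp}(W)$ act on the oscillator representation through the Weyl algebra of $\C^N\otimes W$. For orthogonal $x$ and $y$, the element $x\wedge y$ acts, up to a fixed scalar, by $\sum_\alpha(x\otimes w_\alpha)(y\otimes w^\alpha)$.

In case (B) the elements $a_i\otimes w$ commute. So $(a_i\wedge a_j)$ is the Gram matrix of $2k+2$ vectors in a symplectic module of rank $2k$, and its Pfaffian vanishes.

In case (A) choose an isotropic $a^*$ with $(a,a^*)=1$, and take the $y_i$ orthogonal to $a^*$. Let $E^{\alpha\beta}\in\mfr{sp}(W)$ be the element with symbol $\sum_j(x_j\otimes w^\alpha)(x^j\otimes w^\beta)$, where $\{x_j\}$ and $\{x^j\}$ are dual bases of $\C^N$. Consider
$$D=p-\sum_{\alpha,\beta}E^{\alpha\beta}(a\otimes w_\alpha)(a\otimes w_\beta).$$
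Since $\sum_\alpha(a\otimes w^\alpha)(a\otimes w_\alpha)=0$, the symbol of $D$ in degree four vanishes. So $D$ is an $\Sp(W)$-invariant of degree at most two, and it lies in $\C\oplus\mfr g$. The torus scaling $a$ and $a^*$ by $t$ and $t^{-1}$ acts on $D$ with weight $2$, while its weights on $\C\oplus\mfr g$ are $0$ and $\pm1$. Hence $D=0$. Therefore $p$ vanishes on every quotient of the oscillator representation on which $\Sp(W)$ acts trivially.
\end{proof}

\subsection{The support of $\Pi\otimes\bar\Pi$}

For $b\in\frac12+\Z$ with $b\ge\frac32$, and for $\epsilon>0$, define an open subset of the spherical unitary dual of $G$ by
$$\Omega(b,\epsilon)=\big\{\pi(\kappa):\ |\re\kappa_1-b|<\epsilon,\ \re\kappa_2<b-1+\epsilon\big\}.$$

For $H\in\R^n$ let $a_H$ be the torus element with $t_i>0$ and $|t_i|=e^{H_i}$. Let $\phi_\kappa$ be the spherical function of $\pi(\kappa)$. We recall the standard estimates (cf. \cite[Ch.~VII]{Kna86}). One has $|\phi_\kappa|\le\phi_{\re\kappa}$, and $\phi_\lambda$ is convex and Weyl-invariant as a function of real $\lambda$. For dominant real $\lambda$ and dominant $H$,
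\begin{equation}\label{HC}
e^{(\lambda-\rho)(H)}\ll_\lambda\phi_\lambda(a_H)\le e^{\lambda(H)}\phi_0(a_H)\ll(1+\|H\|)^De^{(\lambda-\rho)(H)},
\end{equation}
where $D$ depends only on $N$.

\begin{prop}\label{square}
Let $\sigma$ be spherical and unitary, and put $\Pi=\theta(\sigma)$ and $b=n-2k-\frac12$. For every $\epsilon>0$, some member of $\Omega(b,\epsilon)$ is weakly contained in $\Pi\otimes\bar\Pi$.
\end{prop}
\begin{proof}
Write $\Pi=\pi(\nu)$. The function $|\phi_\nu|^2$ is the matrix coefficient of a spherical unit vector of $\Pi\otimes\bar\Pi$. Hence $|\phi_\nu|^2=\int\phi_\kappa\,dm(\kappa)$ for a probability measure $m$ on the spherical unitary dual. Every point of the support of $m$ is weakly contained in $\Pi\otimes\bar\Pi$.

\emph{Upper bound.} The spherical function of $\sigma$ is bounded. By (\ref{sph lift}), $\re\nu$ therefore lies in the convex hull of the Weyl orbit of $\nu^0$, and $|\phi_\nu|\le\phi_{\nu^0}$. In dominant order,
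$$\nu^0=\big(n-k-\tfrac12,\ n-k-\tfrac32,\dots,k+\tfrac12,\ \ k,\ k-\tfrac12,\dots,1,\tfrac12\big).$$
Consequently
$$\lambda:=2\nu^0-\rho=\big(b,\ b-1,\dots,\tfrac12,\ \ \tfrac12,\dots,\tfrac12\big)$$
is dominant. By (\ref{HC}) we get $|\phi_\nu(a_H)|^2\ll(1+\|H\|)^{2D}\phi_\lambda(a_H)$.

Let $f\ge0$ be bi-$K$-invariant with compact support, and put $\hat f(\kappa)=\int f\phi_\kappa$. For $r\ge1$,
$$\int|\hat f(\kappa)|^{2r}dm(\kappa)=\int_G(f^**f)^{*r}\,|\phi_\nu|^2\ll_fr^{2D}\hat f(\lambda)^{2r}.$$
Letting $r\to\infty$ gives $|\hat f(\kappa)|\le\hat f(\lambda)$ on the support of $m$. Since $f$ is arbitrary, $|\phi_\kappa|\le\phi_\lambda$ for such $\kappa$. As $G$ is complex, $\phi_\kappa(a_H)\prod_{\alpha>0}\sinh(\alpha(H)/2)$ is an exponential polynomial in $H$ in which every Weyl conjugate of $\kappa$ appears. It follows that $\re\kappa(H)\le\lambda(H)$ for all dominant $H$. In particular
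\begin{equation}\label{hull}
\re\kappa_1\le b,\qquad \re\kappa_1+\re\kappa_2\le2b-1.
\end{equation}

\emph{Lower bound.} We have $\nu_1=n-k-\frac12>\re\nu_2$. Take $H=(t,0,\dots,0)$ and let $t\to\infty$. By Langlands' limit formula, $e^{(\rho_1-\nu_1)t}\phi_\nu(a_H)$ tends to a Gindikin--Karpelevich integral. This integral is a nonzero multiple of $\prod\langle\nu,\alpha^\vee\rangle^{-1}$, the product being over the roots positive on $H$. Since $2\nu_1-\rho_1=b$, we get $|\phi_\nu(a_H)|^2\gg e^{(b-\rho_1)t}$ for large $t$.

If $\re\kappa_1\le b-\epsilon$ held on the whole support of $m$, then (\ref{HC}) would give $|\phi_\nu(a_H)|^2\ll t^De^{(b-\epsilon-\rho_1)t}$, a contradiction. So some $\kappa$ in the support has $\re\kappa_1>b-\epsilon$. By (\ref{hull}) it lies in $\Omega(b,\epsilon)$.
\end{proof}

\section{Nilpotent orbits at a finite place}

Fix a non-trivial character $\psi$ of $F\backslash\A$ and a finite place $v$ with uniformizer $\varpi$. The Lie algebra of $G_v$ is $\mfr g_v=\Lambda^2V_v$. An element $X\in\mfr g_v^*$ is an alternating form on $V_v$. We also regard it as a skew endomorphism of $V_v$, so that it has a rank and Jordan blocks.

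Let $L\subset V_v$ be a lattice and put $\Lambda=\Lambda^2L$. In this section and below, $r$ denotes a large multiple of $4$. Then $K_r=\exp(\varpi^r\Lambda)$ is a compact open subgroup, and we lift these subgroups compatibly to $\wt G_v$. For $r$ large in terms of $X$, the formula
$$\psi_{X,r}(\exp A)=\psi_v\big(\varpi^{-3r/2}X(A)\big)$$
defines a character of $K_r$, by the Campbell--Hausdorff formula.

Let $\tau$ be an irreducible admissible representation of $\wt G_v$. Near the identity its character is a linear combination $\sum_{\mca O}c_{\mca O}\,\hat m_{\mca O}$ of Fourier transforms of the invariant measures $m_{\mca O}$ on nilpotent orbits \cite{LiW12}. We call $\mca O$ \emph{leading} if it is maximal among the orbits with $c_{\mca O}\ne0$.

An $\mfr{sl}_2$-triple through a nilpotent element $X$ gives a grading $\mfr g_v=\bigoplus_i\mfr g_i$, unipotent subgroups $U_1\supseteq U_2$ with Lie algebras $\mfr g_{\ge1}$ and $\mfr g_{\ge2}$, and a character $\psi_X$ of $U_2$. Let $\mca S$ be the irreducible representation of $U_1$ on which $U_2$ acts by $\psi_X$. We need the theorem of M\oe glin and Waldspurger, extended to residue characteristic two by Varma and to covers by Patel.

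\begin{thm}[\cite{MW87}, \cite{Va14}, \cite{Pa15}]\label{MW}
If $X$ lies in a leading orbit of $\tau$, then the space $\mca M=\mathrm{Hom}_{U_1}(\mca S,\tau_{U_2,\psi_X})$ is nonzero and finite-dimensional.
\end{thm}

\begin{lm}\label{types}
Let $X\in\mfr g_v^*$.
\begin{enumerate}
\item[(1)] If $X$ lies in a leading orbit of $\tau$, then $\tau$ contains $\psi_{X,r}$ for all large $r$.
\item[(2)] If $\rk X>2j$, then the Schwartz space $\mca S(V_v^j)$ does not contain $\psi_{X,r}$ for large $r$.
\end{enumerate}
\end{lm}
\begin{proof}
(1) Let $\Lambda^\perp\subset\mfr g_v^*$ be the dual lattice with respect to $\psi_v$. The multiplicity of $\psi_{X,r}$ in $\tau$ is
$$\sum_{\mca O}c_{\mca O}\,m_{\mca O}\big(\varpi^{-3r/2}(X+\varpi^{r/2}\Lambda^\perp)\big).$$
Nilpotent orbits are stable under multiplication by the square $\varpi^{-3r/2}$. For large $r$, the only orbit with $c_{\mca O}\ne0$ that meets $X+\varpi^{r/2}\Lambda^\perp$ is that of $X$. So exactly one term is nonzero.

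(2) Let $f$ be a $\psi_{X,r}$-eigenfunction with $f(x_1,\dots,x_j)\ne0$. Choose a subspace $D_r$ of codimension $j$ orthogonal to the $x_i$. The group $\exp(\varpi^r\Lambda^2(D_r\cap L))$ fixes every $x_i$, so $\psi_{X,r}$ is trivial on it. Hence the values of $X$ on $\Lambda^2(D_r\cap L)$ are $O(|\varpi|^{r/2})$. If this happens for infinitely many $r$, then by compactness of the Grassmannian the form $X$ vanishes on a subspace of codimension $j$. This gives $\rk X\le2j$.
\end{proof}

The next argument follows M\oe glin's proof that leading orbits of classical groups are special \cite{Mo96}.

\begin{prop}\label{local}
Suppose an element $X$ of a leading orbit of $\tau$ has at least five Jordan blocks of size one.
\begin{enumerate}
\item[(1)] The group $Z_v$ acts trivially on $\tau$.
\item[(2)] If in addition $X^2=0$, then $\tau$ is the trivial representation.
\end{enumerate}
\end{prop}
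\begin{proof}
Let $V_0\subseteq V_v$ be the subspace annihilated by the $\mfr{sl}_2$-triple. It is nondegenerate and $\dim V_0\ge5$. Let $W\subset V_v$ be the subspace of weight one, which carries a symplectic form. The symplectic space $\mfr g_1$ is the orthogonal sum of $V_0\otimes W$ and a space on which $\SO(V_0)$ acts trivially. A Lagrangian subspace of $W$ gives a Schr\"odinger model of $\mca S$ in which $\SO(V_0)$ acts by an honest representation, compatibly with its action on $U_1$.

Therefore the preimage $\wt H$ of $\Spin(V_0)$ acts smoothly on $\mca M$. Its subgroup $Z_v$ acts there by the central character of $\tau$. Now (1) follows from Theorem \ref{MW} and Lemma \ref{perfect}.

Suppose $X^2=0$ and $X\ne0$. Then $W\ne0$, $\mfr g_1=V_0\otimes W$, and $\dim V_0=N-2\dim W$ is odd. By (1), $\tau$ is a representation of the linear group $G_v$. The group $\Sp(W)$ centralizes the triple and so acts on $\tau_{U_2,\psi_X}$. On the other hand, $\mca S$ is a tensor product of an odd number of Weil representations of $\Mp(W)$. Thus $\mca M$ is a nonzero finite-dimensional genuine representation of $\Mp(W)$. Since $\Mp(W)$ is perfect, this is impossible by the argument of Lemma \ref{perfect}. So $X=0$. Then $\tau=\mca M$ is finite-dimensional, and hence trivial.
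\end{proof}

\section{Non-uniform lattices}

\begin{prop}\label{nonuniform}
The representation $\Pi_k$ does not occur in $L^2(\Gamma\backslash G)$ for a non-uniform lattice $\Gamma$.
\end{prop}
\begin{proof}
Suppose it does, and take $F$, $V$ and $\pi$ from Proposition \ref{adelic}. Then $V$ is isotropic and $v_0$ is the only archimedean place. By the Hasse--Minkowski theorem there is a finite place $v$ at which $V_v$ has the same Witt index as $V$. Let $\mca O$ be a leading orbit of $\pi_v$.

Let $(\mfr u,p)$ be a pair of type (A) or (B) defined over $F$, and put $\mathbf U=\exp\mfr u$. We claim that
\begin{equation}\label{vanish}
p(X|_{\mfr u})=0\quad\text{for all }X\in\mca O.
\end{equation}
By Lemma \ref{types}(1), for large $r$ there is a nonzero smooth $\varphi\in\pi$ on which $K_r$ acts by $\psi_{X,r}$. By weak approximation, $\varphi(g)\ne0$ for some $g$ with trivial component at $v$. The function $u\mapsto\varphi(ug)$ on $\mathbf U(F)\backslash\mathbf U(\A)$ then has a nonzero Fourier coefficient at some $\xi_r\in\mfr u^*(F)$. By Lemma \ref{ann} every conjugate of $p$ annihilates $\pi_{v_0}$, so $p(\xi_r)=0$. Comparing the actions of $K_r\cap\mathbf U(F_v)$ gives
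$$\psi_v(\xi_r(A))=\psi_v\big(\varpi^{-3r/2}X(A)\big)\quad\text{for }A\in\mfr u(F_v)\cap\varpi^r\Lambda.$$
Hence $\varpi^{3r/2}\xi_r\to X|_{\mfr u}$. Since $p$ is homogeneous, (\ref{vanish}) follows.

The orbit $\mca O$ is Zariski dense in its geometric orbit, so (\ref{vanish}) holds for all geometric conjugates of $(\mfr u,p)$. Type (A) gives $(Xa,Xa)=0$ for every isotropic vector $a$. Thus $X^2$ is a scalar, and so $X^2=0$. The Jordan type of $X$ is then $(2^{2j},1^{N-4j})$, and its image is an isotropic subspace of dimension $2j$.

If the Witt index of $V$ is less than $2k+2$, then $j\le k$ by the choice of $v$. Otherwise a pair of type (B) exists over $F$. Then the form $X$ is degenerate on every isotropic subspace of dimension $2k+2$, and again $j\le k$. In both cases $N-4j\ge5$, so $\pi_v$ is trivial by Proposition \ref{local}(2). By strong approximation $\pi$ consists of constant functions. This contradicts $\pi_{v_0}=\Pi_k$.
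\end{proof}

\section{Poles of $L$-functions and theta lifts}

In this section and the next, $V$ is anisotropic. We extend automorphic representations of $\SO(V)$ to $\Or(V)=\SO(V)\times\{\pm1\}$ by letting the second factor act trivially. We use four known results.

\begin{enumerate}
\item[(T1)] \emph{Theta towers} (\cite{Ra82}, \cite{Ra84}, \cite{Ku86}, \cite{Ho89}, \cite{AB95}). For an irreducible cuspidal representation of $\Or(V)(\A)$, the first nonzero theta lift to the groups $\Mp_{2j}(\A)$ is cuspidal and has $j\le N$. For one of $\Mp_{2j}(\A)$, the first nonzero lift to the split groups $\Or_{2l+1}(\A)$ is cuspidal and has $l\le2j$. Take an irreducible summand of the lift. Let $v$ be outside a finite set of places, or let $v=v_0$ with the given representation spherical at $v_0$. Then both local components are spherical. The larger of their two multisets is the union of a quadratic twist of the smaller one with
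$$\{\eta_v|\cdot|^i:\ i=-d+\tfrac12,\dots,d-\tfrac12\},$$
where $d$ is the difference of the ranks. The twisting character and $\eta_v$ are local components of fixed quadratic Hecke characters.

\item[(T2)] \emph{Transfer} (Cai--Friedberg--Kaplan \cite{CFK24}). Every irreducible cuspidal representation of split $\SO_{2l+1}(\A)$ has a transfer to an irreducible automorphic representation of $\GL_{2l}(\A)$ which is the local Langlands transfer at almost all finite places and at all archimedean places.

\item[(T3)] \emph{Bounds} (Luo--Rudnick--Sarnak \cite{LRS99}). At any place where a unitary cuspidal representation of $\GL_d(\A)$ is spherical, its exponents have absolute value at most $\frac12-\frac1{d^2+1}$.

\item[(T4)] \emph{Poles} (Ginzburg--Jiang--Soudry \cite[Thm.~1.1]{GJS09}, following Kudla--Rallis and M\oe glin; see also \cite{Ya14}). Let $\tau$ be an irreducible cuspidal representation of $\Or(V)(\A)$, and let $\eta$ be a quadratic Hecke character, composed with the spinor norm. Suppose the partial standard $L$-function $L^S(s,\tau\otimes\eta)$ has a pole at a real $s_0>\frac12$. Then a twist of $\tau\otimes\eta$ by an automorphic sign character has a nonzero theta lift to $\Mp_{2j}(\A)$ for some $j\le\frac N2-s_0$.
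\end{enumerate}

The passage from a large archimedean exponent to a pole, and then to a theta lift, is the strategy of \cite{BMM17}. We replace Arthur's classification by (T1)--(T3), and we need a version that is stable under small changes of the parameter. Put
$$\delta=\frac1{16N^2+1},\qquad\epsilon=\frac\delta2.$$

\begin{prop}\label{pole}
Let $\tau$ be an irreducible automorphic representation of $\SO(V)(\A)$ with $\tau_{v_0}\in\Omega(b,\epsilon)$, where $b\in\frac12+\Z$ and $b\ge\frac32$. Then there is an automorphic character $\chi$ of $\Or(V)(\A)$, trivial on the image of $\G(\A)$, such that $\tau\otimes\chi$ has a nonzero theta lift to $\Mp_{2j}(\A)$ for some $j\le n-b-\frac12$.
\end{prop}
\begin{proof}
Write $\tau_{v_0}=\pi(\kappa)$. Apply (T1) twice and then (T2), and take the cuspidal support of the resulting representation of a general linear group. We obtain integers $m_i$, possibly negative, and cuspidal representations $\varrho_i$ of $\GL_{d_i}(\A)$ with $d_i\le4N$, such that
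\begin{equation}\label{virtual}
c(\tau_v)=\sum_im_i\,c(\varrho_{i,v})
\end{equation}
as virtual multisets. This holds for $v=v_0$ and for all $v$ outside a finite set $S$. The $\varrho_i$ need not be unitary, and they include the Hecke characters contributed by (T1). By construction, every exponent of every $\varrho_{i,v_0}$ is one of the $\pm\re\kappa_h$ or lies in $\frac12+\Z$. So it is either less than $b-1+\epsilon$, or within $\epsilon$ of $b+m$ for an integer $m\ge0$.

Let $t_i\in\R$ be such that $\varrho_i|\det|^{-t_i}$ is unitary. At each place in (\ref{virtual}), the exponents of $\varrho_{i,v}$ have mean $t_i$, and by (T3) they lie within $\frac12-\delta$ of $t_i$. In particular they differ from one another by less than $1-2\epsilon$. The indices therefore fall into classes $I_-,I_0,I_1,\dots$. For $i\in I_-$ all exponents of $\varrho_{i,v_0}$ are less than $b-1+\epsilon$. For $i\in I_m$ they are all within $\epsilon$ of $b+m$. The same inequalities hold for $t_i$.

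Counting members in (\ref{virtual}) at $v_0$ gives
$$\sum_{i\in I_0}m_id_i=1,\qquad\sum_{i\in I_m}m_id_i=0\quad(m\ge1).$$
Now let $v\notin S$. The exponents of $\varrho_{i,v}$ are less than $b-\frac12$ for $i\in I_-$, and they lie in the open interval $(b+m-\frac12,b+m+\frac12)$ for $i\in I_m$. These ranges are disjoint, and $c(\tau_v)$ is an honest multiset. It follows that $c(\tau_v)$ has exactly one member of exponent at least $b-\frac12$. Taking products over $I_0$ in (\ref{virtual}), we see that this member is $\omega_v$, where
$$\omega=\prod_{i\in I_0}\omega_i^{m_i}$$
and $\omega_i$ is the central character of $\varrho_i$.

The Hecke character $\omega$ has exponent $e=\re\kappa_1$, as one sees at $v_0$. Since $\tau_v$ is unitary and $c(\tau_v)$ is stable under inversion, $c(\tau_v)$ is stable under complex conjugation. Hence $\omega_v$ is real for all $v\notin S$, and $\omega=\eta|\cdot|^e$ with $\eta^2=1$.

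The members $\omega_v^{-1}$ contribute the factor $\zeta_F^S(s-e)$ to $L^S(s,\tau\otimes\eta)$. All other members of $c(\tau_v)$ have exponent greater than $\frac12-b$. Their Euler product thus converges absolutely, and is nonzero, for $\re s>b+\frac12$. So $L^S(s,\tau\otimes\eta)$ has a pole at $s_0=e+1>b+1-\epsilon$. By (T4) we get a nonzero lift with $j<n-b-\frac12+\epsilon$. Since $n-b-\frac12$ is an integer, this completes the proof.
\end{proof}

\section{Uniform lattices}\label{uniform}

Let $\sigma$ and $\Gamma$ be as in Theorem \ref{main2}. Put $\Pi=\theta(\sigma)$, and take $F$, $V$ and $\pi$ from Proposition \ref{adelic}.

\subsection{Descent to the special orthogonal group}

Let $\mca Y=\SO(V)(F)\backslash\SO(V)(\A)$, and let $\mca Y^1\subseteq\mca Y$ be the image of $\G(\A)$. Both spaces are compact. A spinor norm in $F^\times$ which is a square at every place is a square in $F$. Hence
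$$\mca Y^1\simeq\G(F)Z_\A\backslash\wt\G(\A).$$

\begin{lm}\label{extend}
For every irreducible summand $\tau^1$ of $L^2(\mca Y^1)$ there is an irreducible automorphic representation $\tau$ of $\SO(V)(\A)$ such that $\tau_{v_0}\simeq\tau^1_{v_0}$, and such that $\tau^1_v$ is a quotient of $\tau_v|_{G_v}$ for all finite $v$.
\end{lm}
\begin{proof}
Restriction $C(\mca Y)\to C(\mca Y^1)$ is surjective, and automorphic forms are dense in $C(\mca Y)$. So for some irreducible $\tau$, restriction followed by projection to $\tau^1$ is a nonzero $\G(\A)$-equivariant map. At $v_0$ we use that $G\to\SO(N,\C)$ is surjective.
\end{proof}

The next lemma is the tensor product principle of Burger and Sarnak \cite{BS91}. We include the proof, since we need it at two places and for a cover.

\begin{lm}\label{BS}
Let $v$ be finite. As a representation of $G_{v_0}\times G_v$, the tensor product $\pi\otimes\bar\pi$ is weakly contained in $L^2(\mca Y^1)$.
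\end{lm}
\begin{proof}
Give all compact quotients their invariant probability measures. Let $u\in\pi\otimes\bar\pi$ be represented by a continuous function $u(g,g')$; such vectors are dense. Fix a finite place $v'\ne v$. For $h\in\wt G_{v'}$ put $u_h(g)=u(g,gh)$. Since $Z_\A$ acts on $\pi$ by a unitary character, $u_h$ is a function on $\mca Y^1$. The map $u\mapsto u_h$ commutes with $G_{v_0}\times G_v$.

By strong approximation and the Howe--Moore theorem, the action of $G_{v'}$ on $\G(F)\backslash\G(\A)$ is mixing. Approximating $|u|^2$ uniformly by sums of products, we get $\|u_h\|\to\|u\|$ as $h\to\infty$. Let $T\in C_c(G_{v_0}\times G_v)$, and let $\|T\|$ be its operator norm on $L^2(\mca Y^1)$. Then
$$\|Tu\|=\lim_h\|Tu_h\|\le\|T\|\lim_h\|u_h\|=\|T\|\,\|u\|.\qedhere$$
\end{proof}

\begin{prop}\label{descent}
The group $Z_\A$ acts trivially on $\pi$.
\end{prop}
\begin{proof}
At the archimedean places the center of the spin group acts trivially, by the choice of $\pi$. So it suffices to treat $Z_v$ for finite $v$. Let $\mca O$ be a leading orbit of $\pi_v$. We first show that
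\begin{equation}\label{difference}
\rk(X_1-X_2)\le4k\quad\text{for all }X_1,X_2\in\mca O.
\end{equation}

Suppose $X=X_1-X_2$ has rank greater than $4k$. By Lemma \ref{types} we can fix $r$ with two properties. First, $\pi_v\otimes\bar\pi_v$ contains $\psi_{X,r}$. Second, none of the spaces $\mca S(V_v^j)$ with $j\le2k$ contains $\psi_{\pm X,r}$. Let $e_X\in C_c(G_v)$ be the projector onto $\psi_{X,r}$.

Put $b=n-2k-\frac12\ge\frac32$. The closure of the spherical Hecke algebra in $C^*(G)$ is the algebra of continuous functions vanishing at infinity on the spherical unitary dual. By Proposition \ref{square}, it has an element $f$ supported in $\Omega(b,\epsilon)$ that acts non-trivially on $\Pi\otimes\bar\Pi$. Then $f\otimes e_X$ acts non-trivially on $\pi\otimes\bar\pi$. By Lemma \ref{BS} it acts non-trivially on some irreducible summand $\tau^1$ of $L^2(\mca Y^1)$.

Take $\tau$ from Lemma \ref{extend}. Then $\tau_{v_0}\in\Omega(b,\epsilon)$, and $\tau_v$ contains $\psi_{X,r}$. By Proposition \ref{pole}, a twist $\tau\otimes\chi$ has a nonzero theta lift to $\Mp_{2j}(\A)$ with $j\le2k$. So $\tau_v\otimes\chi_v$ or its contragredient is a quotient of the Weil representation $\mca S(V_v^j)$. As $\chi_v$ is trivial on $G_v$, this contradicts the choice of $r$. We have proved (\ref{difference}).

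The condition (\ref{difference}) persists on the closure of the geometric orbit. Suppose the elements of $\mca O$ had rank at least $2k+2$. Their Jordan type would dominate $(2^{2k+2},1^{N-4k-4})$, so the closure would contain the orbit of that type. Two elements of that orbit whose images are dual isotropic subspaces have a difference of rank $4k+4$. This is impossible. Since ranks are even, the elements of $\mca O$ have rank at most $2k$.

A Jordan block of size $d\ge2$ contributes $d-1\ge d/2$ to the rank. Hence there are at least $N-4k\ge5$ blocks of size one, and Proposition \ref{local}(1) applies.
\end{proof}

\subsection{Proof of Theorem \ref{main2}}

By Proposition \ref{descent}, $\pi$ is a summand of $L^2(\mca Y^1)$. Lemma \ref{extend} gives an automorphic representation $\tau$ of $\SO(V)(\A)$ with $\tau_{v_0}=\Pi=\pi(\nu)$. Now put $b=n-k-\frac12$. The exponents of $\sigma$ are at most $k$, and $k<b-1$. By (\ref{sph lift}) we have $\nu_1=b$ and $\re\nu_2=b-1$, so $\Pi\in\Omega(b,\epsilon)$.

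By Proposition \ref{pole}, some twist $\tau\otimes\chi$ has a nonzero theta lift to $\Mp_{2j}(\A)$ with $j\le k$. Take $j$ minimal. The lift is then cuspidal; let $\Sigma$ be an irreducible summand.

The character $\chi_{v_0}$ is $\mathbf 1$ or $\det$. The compact group $\Or(N)$ acts on the Fock model at $v_0$ as it does on polynomials on $\C^N\otimes\C^{2j}$. Since $2j<N$, the character $\det$ does not appear there. It does appear in $\Pi\otimes\det$, so $\chi_{v_0}=\mathbf 1$. By (T1), $\Sigma_{v_0}$ is spherical and
$$c(\Pi)=c(\Sigma_{v_0})\cup\big\{|\cdot|^i:\ i=-(n-j-\tfrac12),\dots,n-j-\tfrac12\big\}.$$
The largest exponent of $\Pi$ is $n-k-\frac12$, so $j=k$. Comparing with (\ref{sph lift}) gives $\Sigma_{v_0}\simeq\sigma$. \qed

\begin{cor}\label{cor uniform}
The representation $\Pi_k$ does not occur in $L^2(\Gamma\backslash G)$ for a uniform lattice $\Gamma$.
\end{cor}
\begin{proof}
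Otherwise Theorem \ref{main2} gives a nonzero cusp form on $\Mp_{2k}(\A)$ invariant under $\Sp(2k,F_{v_0})$. Let $\mathbf U$ be the unipotent radical of the Siegel parabolic. The subgroup $\mathbf U(F)\mathbf U(F_{v_0})$ is dense in $\mathbf U(\A)$. So the form equals its constant term along $\mathbf U$, which is zero.
\end{proof}

\section{The residual spectrum of the double cover}

It remains to treat $N-4k\in\{1,3\}$. In dominant order we then have
$$\nu^0=\big(\tfrac n2,\tfrac{n-1}2,\dots,1,\tfrac12\big).$$
The automorphic representation we need is the theta representation of \cite{BFG03}. We recall its construction for the spin group.

\begin{prop}\label{exist}
If $N-4k\le3$, then $\Pi_k$ occurs in $L^2(\Gamma\backslash G)$ for some lattice $\Gamma$.
\end{prop}
\begin{proof}
Let $F=\mathbf Q(\sqrt{-1})$, let $V$ be split, and consider the Brylinski--Deligne cover of degree two. Put $n_\alpha=2$ for long roots and $n_\alpha=1$ for short roots. By \cite[Ch.~3]{Gao14}, the center of the covering torus has a genuine automorphic character which is trivial on the elements $\wt h_\alpha(a^{n_\alpha})$. Form the Eisenstein series induced from the Borel subgroup with this character and parameter $\nu$. By the Gindikin--Karpelevich formula for covers \cite[Ch.~4]{Gao14}, the unramified part of the intertwining operator attached to a Weyl element $w$ is
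$$\prod_{\alpha>0,\ w\alpha<0}\frac{\zeta_F^S(n_\alpha\langle\nu,\alpha^\vee\rangle)}{\zeta_F^S(1+n_\alpha\langle\nu,\alpha^\vee\rangle)}.$$
The remaining local operators converge and are nonzero in the positive chamber.

The number $n_\alpha\langle\nu^0,\alpha^\vee\rangle$ equals $1$ for simple $\alpha$ and exceeds $1$ for all other positive roots. So only the longest Weyl element contributes to the $n$-fold residue of the constant term at $\nu^0$, and its contribution is nonzero. The residue has the single exponent $-\nu^0$, so it is square integrable by Langlands' criterion \cite[I.4.11]{MW95}. Its component at $v_0$ is the Langlands quotient $\pi(\nu^0)=\Pi_k$. We take for $\Gamma$ the intersection of $\G(F)$ with a small compact open subgroup of the cover of $\G(\A_f)$.
\end{proof}

Part (i) of Theorem \ref{main} follows from Proposition \ref{nonuniform}, Corollary \ref{cor uniform} and Proposition \ref{exist}. Part (ii) is Proposition \ref{isolated}.

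\section{Discussions and future work}

We have treated one family of unipotent representations. The argument needs an exponent of $\Pi\otimes\bar\Pi$ that is separated from the others, and it gives nothing when that tensor product is tempered.

\begin{enumerate}
\item[] Problem[1]. Determine all unipotent representations of a complex simple group that occur in $L^2(\Gamma\backslash G)$ for some lattice.
\end{enumerate}

The lattices in Proposition \ref{exist} are non-uniform, and Theorem \ref{main2} does not cover the range $N-4k\le3$.

\begin{enumerate}
\item[] Problem[2]. Decide for which $n$ the representation $\pi(\frac n2,\dots,1,\frac12)$ occurs for a uniform lattice.
\end{enumerate}

Finally, Proposition \ref{descent} carries a bound on nilpotent orbits from the complex place to the finite places of an anisotropic group. One expects such a relation in much greater generality.

\begin{enumerate}
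\item[] Problem[3]. For automorphic representations of covers of anisotropic groups, compare the wave front set at a complex place with the leading orbits at the finite places.
\end{enumerate}

\begin{thebibliography}{GRS97b}
\bibitem[AB95]{AB95} J. Adams and D. Barbasch, \emph{Reductive dual pair correspondence for complex groups}, J. Funct. Anal. 132 (1995).
\bibitem[Ar89]{Ar89} J. Arthur, \emph{Unipotent automorphic representations: conjectures}, Ast\'erisque 171--172 (1989).
\bibitem[Ba89]{Ba89} D. Barbasch, \emph{The unitary dual for complex classical Lie groups}, Invent. Math. 96 (1989).
\bibitem[BMM17]{BMM17} N. Bergeron, J. Millson and C. M\oe glin, \emph{Hodge type theorems for arithmetic manifolds associated to orthogonal groups}, Int. Math. Res. Not. (2017).
\bibitem[BD01]{BD01} J.-L. Brylinski and P. Deligne, \emph{Central extensions of reductive groups by $\mathbf K_2$}, Publ. Math. IH\'ES 94 (2001).
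\bibitem[BFG03]{BFG03} D. Bump, S. Friedberg and D. Ginzburg, \emph{Small representations for odd orthogonal groups}, Int. Math. Res. Not. (2003).
\bibitem[BLS92]{BLS92} M. Burger, J.-S. Li and P. Sarnak, \emph{Ramanujan duals and automorphic spectrum}, Bull. Amer. Math. Soc. 26 (1992).
\bibitem[BS91]{BS91} M. Burger and P. Sarnak, \emph{Ramanujan duals II}, Invent. Math. 106 (1991).
\bibitem[CFK24]{CFK24} Y. Cai, S. Friedberg and E. Kaplan, \emph{Doubling constructions: global functoriality for non-generic cuspidal representations}, Invent. Math. 238 (2024); arXiv:1802.02637.
\bibitem[De96]{De96} P. Deligne, \emph{Extensions centrales de groupes alg\'ebriques simplement connexes et cohomologie galoisienne}, Publ. Math. IH\'ES 84 (1996).
\bibitem[Gao14]{Gao14} F. Gao, \emph{The Gindikin--Karpelevich formula and constant terms of Eisenstein series for Brylinski--Deligne extensions}, Ph.D. thesis, National University of Singapore, 2014.
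\bibitem[Gi19]{Gi19} D. Ginzburg, \emph{On certain global constructions of automorphic forms related to a small representation of $F_4$}, J. Number Theory 200 (2019).
\bibitem[GJS09]{GJS09} D. Ginzburg, D. Jiang and D. Soudry, \emph{Poles of $L$-functions and theta liftings for orthogonal groups}, J. Inst. Math. Jussieu 8 (2009).
\bibitem[GRS97a]{GRS97a} D. Ginzburg, S. Rallis and D. Soudry, \emph{On the automorphic theta representation for simply laced groups}, Israel J. Math. 100 (1997).
\bibitem[GRS97b]{GRS97b} D. Ginzburg, S. Rallis and D. Soudry, \emph{Cubic correspondences arising from $G_2$}, Amer. J. Math. 119 (1997).
\bibitem[GGS21]{GGS21} R. Gomez, D. Gourevitch and S. Sahi, \emph{Whittaker supports for representations of reductive groups}, Ann. Inst. Fourier 71 (2021).
\bibitem[Gr78]{Gr78} P. Green, \emph{The local structure of twisted covariance algebras}, Acta Math. 140 (1978).
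\bibitem[Ho89]{Ho89} R. Howe, \emph{Transcending classical invariant theory}, J. Amer. Math. Soc. 2 (1989).
\bibitem[JLS16]{JLS16} D. Jiang, B. Liu and G. Savin, \emph{Raising nilpotent orbits in wave-front sets}, Represent. Theory 20 (2016).
\bibitem[Kna86]{Kna86} A. Knapp, \emph{Representation theory of semisimple groups}, Princeton University Press, 1986.
\bibitem[Kne79]{Kne79} M. Kneser, \emph{Normalteiler ganzzahliger Spingruppen}, J. Reine Angew. Math. 311/312 (1979).
\bibitem[Ku86]{Ku86} S. Kudla, \emph{On the local theta-correspondence}, Invent. Math. 83 (1986).
\bibitem[Li89a]{Li89a} J.-S. Li, \emph{Singular unitary representations of classical groups}, Invent. Math. 97 (1989).
\bibitem[Li89b]{Li89b} J.-S. Li, \emph{On the classification of irreducible low rank unitary representations of classical groups}, Compositio Math. 71 (1989).
\bibitem[LiW12]{LiW12} W.-W. Li, \emph{La formule des traces pour les rev\^etements de groupes r\'eductifs connexes II}, Ann. Sci. \'Ec. Norm. Sup\'er. 45 (2012).
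\bibitem[LRS99]{LRS99} W. Luo, Z. Rudnick and P. Sarnak, \emph{On the generalized Ramanujan conjecture for $\GL(n)$}, Proc. Sympos. Pure Math. 66, Part 2 (1999).
\bibitem[Mo96]{Mo96} C. M\oe glin, \emph{Front d'onde des repr\'esentations des groupes classiques $p$-adiques}, Amer. J. Math. 118 (1996).
\bibitem[MW87]{MW87} C. M\oe glin and J.-L. Waldspurger, \emph{Mod\`eles de Whittaker d\'eg\'en\'er\'es pour des groupes $p$-adiques}, Math. Z. 196 (1987).
\bibitem[MW95]{MW95} C. M\oe glin and J.-L. Waldspurger, \emph{Spectral decomposition and Eisenstein series}, Cambridge University Press, 1995.
\bibitem[Pa15]{Pa15} S. P. Patel, \emph{A theorem of M\oe glin and Waldspurger for covering groups}, Pacific J. Math. 273 (2015); arXiv:1403.4875.
\bibitem[Pr04]{Pr04} G. Prasad, \emph{Deligne's topological central extension is universal}, Adv. Math. 181 (2004).
\bibitem[PR96]{PR96} G. Prasad and A. Rapinchuk, \emph{Computation of the metaplectic kernel}, Publ. Math. IH\'ES 84 (1996).
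\bibitem[Ra82]{Ra82} S. Rallis, \emph{Langlands' functoriality and the Weil representation}, Amer. J. Math. 104 (1982).
\bibitem[Ra84]{Ra84} S. Rallis, \emph{On the Howe duality conjecture}, Compositio Math. 51 (1984).
\bibitem[Ta23]{Ta23} M. Tadi\'c, \emph{Unitarizability in corank three for classical $p$-adic groups}, Mem. Amer. Math. Soc. 286 (2023); arXiv:2006.12609.
\bibitem[Va14]{Va14} S. Varma, \emph{On a result of Moeglin and Waldspurger in residual characteristic 2}, Math. Z. 277 (2014).
\bibitem[Ya14]{Ya14} S. Yamana, \emph{$L$-functions and theta correspondences}, Invent. Math. 196 (2014).
\end{thebibliography}

\end{document}
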